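\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\newtheorem*{rem*}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Pow}[1]{\mathcal{P}(#1)}
\DeclareMathOperator{\crt}{crit}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\pred}{pred}
\DeclareMathOperator{\OR}{OR}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\ck}{CK}

\begin{document}
\title{On the Consistency Strength of $u_{2}=\omega_{2}$}
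\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the statement that every real has a sharp and the second uniform
indiscernible $u_{2}$ is $\omega_{2}$. Steel and Welch obtained from it an inner
model with a strong cardinal, and it can be forced from a Woodin cardinal with a
measurable cardinal above.

We will show that it implies the existence of an inner model with a Woodin
cardinal. If moreover every subset of $\omega_{1}$ has a sharp, then it implies
$\boldsymbol{\Delta}_{2}^{1}$-determinacy.

On the way we will prove that below a Woodin cardinal the mouse order on
countable mice has cofinality at most $\omega_{1}$. For this we amalgamate two
copies of an iteration tree over a countable hull.
\end{abstract}

\section{Introduction}

In the introduction to `The maximality of the core model' \cite{Max},
Schimmerling and Steel name the consistency strength of $u_{2}=\aleph_{2}$ as an
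open question, and they relate it to the universality of initial segments of the
core model $K$.

Here it is assumed that every real has a sharp, and $u_{2}$ is the least ordinal
above $\omega_{1}$ which is a Silver indiscernible of $L[x]$ for every real $x$.
It is well known that
\[
u_{2}=\sup\{\omega_{1}^{+L[x]}:x\in\RR\}=\boldsymbol{\delta}_{2}^{1}\leq\omega_{2},
\]
where $\boldsymbol{\delta}_{2}^{1}$ is the supremum of the lengths of the
$\boldsymbol{\Delta}_{2}^{1}$ prewellorders of the reals. Thus $u_{2}=\omega_{2}$
is an effective failure of the Continuum Hypothesis in the sense of prewellorders:
those of complexity $\boldsymbol{\Delta}_{2}^{1}$ have lengths unbounded in $\omega_{2}$.

By theorems of Shelah and Woodin, $u_{2}=\omega_{2}$ can be forced from a Woodin
cardinal with a measurable cardinal above, see \cite[Chapter 3]{Woodin}. Steel
and Welch showed in \cite{SW} that it yields an inner model with a strong
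cardinal, and to our knowledge this has remained the best lower bound. Further
results at that level are in \cite{FS} and \cite{CZ}. Without the sharps,
$\boldsymbol{\delta}_{2}^{1}=\omega_{2}$ is weak, see \cite{FW}.

We will prove that if every real has a sharp and $u_{2}=\omega_{2}$, then every
real belongs to an inner model with a Woodin cardinal, see Theorem
\ref{thm:main}. No measurable cardinal is assumed.

Our starting point is the method of Kruschewski and Schlutzenberg
\cite[Section 2]{KS}. They bound the last models of iteration trees of length
$\delta+1$ by collapsing $\delta$ and applying $\Sigma_{1}^{1}$-bounding, and they
use this to read off the mouse order from cardinal successors. They also show
that for normal trees such bounds break down at about the level of an admissible
mouse with a Woodin cardinal. In Section \ref{sec:bounding} we apply the method to
stacks of trees, where no branch has to be chosen at the last step. It follows
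that if $u_{2}=\omega_{2}$ and there is no inner model with a Woodin cardinal,
then no $\omega_{1}$ countable mice are cofinal in the mouse order. Related
boundedness arguments appear in \cite{SW}, \cite{Hjorth} and
\cite[Chapter 3]{Woodin}. The idea of viewing the iteration of a measure as a
stack on $K$ is Schindler's \cite{Simple}.

In Section \ref{sec:order} we show that below a Woodin cardinal some $\omega_{1}$
countable mice \emph{are} cofinal, see Theorem \ref{thm:cofinal}. The difficulty
beyond a strong cardinal is that a coiteration may move $\omega_{1}$ by extenders
overlapping it. We overcome it with the amalgamation Lemma \ref{lem:key}, which is
the main new ingredient. Its proof has some resemblance to the tree embeddings of
Schlutzenberg \cite{Stacks} and Steel \cite{Pairs}. Extenders derived from
countable hulls are used in a related way by Caicedo and Zeman \cite{CZ}, and our
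final contradiction is modelled on Steel's argument for saturated ideals in
\cite[\S7]{CMIP}.

Our notation is that of \cite{Outline}. Premice are $1$-small and have
Mitchell--Steel indexing, and normal trees are $0$-maximal. Inner models are
proper classes and satisfy $ZFC$. If there is one with a Woodin cardinal, then
there is one of the form $L[a]$ for a set of ordinals $a$, so this is a first
order statement. The cardinals $\omega_{1}$ and $\omega_{2}$ are those of $V$,
unless we say otherwise.

\section{Bounding the Iterates of a Countable Mouse\label{sec:bounding}}

The aim of this section is Theorem \ref{thm:unbounded}, which translates
$u_{2}=\omega_{2}$ into a statement about the mouse order. We begin with some
terminology and the known results that we need. Our anti-large-cardinal
hypothesis will be the following.
\begin{itemize}
\item[$(\dagger)$] There is no $B\subset\omega_{1}$ such that $L[B]$ has an inner
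model with a Woodin cardinal.
\end{itemize}

\begin{defn}
A premouse is \emph{tidy} if it is passive, models $ZFC^{-}$, has a largest
cardinal, and has no Woodin cardinal. By a \emph{mouse} we mean a tidy premouse
whose countable elementary substructures are all
$(0,\omega_{1},\omega_{1})$-iterable. A phalanx $(P,P',\lambda)$ is
\emph{countably iterable} if its models are well-founded and its countable
elementary substructures are all normally $\omega_{1}$-iterable.

Let $M$ and $Q$ be tidy. We write $M\leq^{*}Q$ if $M$ embeds elementarily into an
initial segment of the last model of some normal tree on $Q$. We say that $M$
\emph{iterates past} $Q$ if the coiteration $(\T,\U)$ of $(M,Q)$ is successful,
the main branch of $\U$ does not drop, and the last model of $\U$ is a proper
initial segment of the last model of $\T$.

A set $\F$ of countable mice is \emph{cofinal} if for every countable mouse $M$
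there is $P\in\F$ with $M\leq^{*}P$.
\end{defn}

Tidy premice are properly small in the sense of \cite[6.12]{CMIP}. The next lemma
collects standard facts, see \cite[\S\S2, 6]{CMIP}, \cite[Section 2]{JS} and
\cite[Section 2]{CZ}.

\begin{lem}
\label{lem:basic}The following hold, where in (3) and (4) we assume $(\dagger)$.
\begin{enumerate}
\item A normal tree on a tidy premouse has at most one cofinal well-founded branch.
\item If $M$ is tidy, $P$ is a mouse, and $M\leq^{*}P$, then $M$ is a mouse.
\item The iterability of a countable tidy premouse, or of a countable phalanx of
tidy premice, is absolute between $V$ and any inner model in which it is countable.
\item If $B\subset\omega_{1}$, then in $L[B]$ every mouse is normally iterable for
trees of any set length. Hence countable mice are $\omega_{2}$-iterable, and if
$M,Q\in L[B]$ are mice with $M\not\leq^{*}Q$, then $M$ iterates past $Q$.
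\end{enumerate}
\end{lem}

The point of $(\dagger)$ is that every relevant tree $\T$ of limit length has a
$Q$-structure of the form $J_{\gamma}(\M(\T))$. This makes the iterability of
countable structures $\Pi_{2}^{1}$, and it allows one to reflect longer trees to
countable ones.

\begin{thm}[Jensen, Steel {\cite[Theorem 1.1]{JS}}]
\label{thm:JS}Suppose that there is no inner model with a Woodin cardinal. Then
the core model $K$ exists, is iterable, is unchanged by set forcing, and computes
the successors of singular cardinals correctly. Moreover, the set of proper
initial segments of $K|\omega_{1}$ is defined over $J_{\omega_{1}}(\RR)$ by a
fixed formula.
\end{thm}

In particular, $K|\theta$ is a mouse whenever $\theta$ is a successor cardinal of
$K$. (For the passage from normal trees to transfinite stacks see also
\cite{Stacks}.)

\begin{thm}[Schindler {\cite[Theorem 2.1]{Iterates}}]
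\label{thm:Schindler}Suppose that there is no inner model with a Woodin cardinal,
$\kappa<\Omega$ are measurable, and $K$ is built below $\Omega$. Let $j$ be the
ultrapower embedding of $V$ by a normal measure on $\kappa$. Then there is a normal
tree on $K$ with last model $j(K)$ whose main branch does not drop and has the
embedding $j\restriction K$.
\end{thm}

We state the theorem of Steel and Welch relativized to a real.

\begin{thm}[Steel, Welch \cite{SW}]
\label{thm:SW}If every real has a sharp and $u_{2}=\omega_{2}$, then every real
belongs to an inner model with a strong cardinal.
\end{thm}

\begin{defn}
Let $M$ be countable and tidy and let $\delta\leq\omega_{1}$ be a limit ordinal. A
\emph{stack of length $\delta$} on $M$ is a sequence
$\langle M_{\xi},\T_{\xi}:\xi<\delta\rangle$ such that $M_{0}=M$, $\T_{\xi}$ is a
countable normal tree on $M_{\xi}$ with last model $M_{\xi+1}$ whose main branch
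does not drop, and $M_{\xi}$ is the direct limit of the earlier models if $\xi$ is
a limit. We write $M_{\delta}$ for the direct limit of the whole stack.
\end{defn}

The bounding argument of \cite{KS} takes the following form for stacks.

\begin{lem}
\label{lem:bounding}Let $P$ be a countable mouse which is coded by the real $x$,
and let $M\leq^{*}P$ be countable and tidy. Then for every stack of length
$\omega_{1}$ on $M$ we have $\OR^{M_{\omega_{1}}}<\omega_{1}^{+L[x]}$.
\end{lem}

\begin{proof}
Set $\delta=\omega_{1}$, let $g\subset\col(\omega,\delta)$ be $V$-generic, and let
$z\in L[x][g]$ be a real which codes $x$ and $(\delta,<)$. In $V[g]$ consider the
tuples $(\U,N,\sigma,\vec{\T})$ such that
\begin{enumerate}
\item $\U$ is a normal tree on $P$, $N$ is tidy, and $\sigma$ embeds $N$
elementarily into an initial segment of the last model of $\U$,
\item $\vec{\T}=\langle N_{\xi},\T_{\xi}:\xi<\delta\rangle$ is a stack on $N$, and
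\item $\U$ and all $\T_{\xi}$ have length less than $\delta$, and all their models
have height less than $\delta$.
\end{enumerate}
Let $A$ be the set of reals which code a linear order isomorphic to the ordinals
of $N_{\delta}$ for some such tuple.

The set $A$ is $\Sigma_{1}^{1}(z)$. Indeed, by (3) every instance of
well-foundedness required in (1) and (2) is witnessed by an isomorphism with an
initial segment of the order coded by $z$. The remaining conditions are
$\Delta_{1}^{1}(z)$ in the codes.

\begin{claim*}
Every element of $A$ codes a well-order.
\end{claim*}
\begin{proof}
Otherwise, in $V[g]$ there is a countable tuple as in (1) and (2), with a stack of
some countable limit length, whose direct limit is ill-founded. This is a
$\Sigma_{2}^{1}(x)$ statement, so there is such a tuple in $V$. By Lemma
\ref{lem:basic}(2) its model $N$ is a mouse, and by Lemma \ref{lem:basic}(1) the
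stack follows the strategy of $N$. Contradiction!
\end{proof}

By $\Sigma_{1}^{1}$-bounding, the order types of the elements of $A$ are less than
$\omega_{1}^{\ck}(z)<\omega_{1}^{L[x][g]}=\delta^{+L[x]}$. Finally, by the
L\"owenheim--Skolem Theorem, $M\leq^{*}P$ is witnessed by a tree which is countable
in $V$. So the given stack is part of a tuple satisfying (1)--(3).
\end{proof}

We can now prove the main result of this section.

\begin{thm}
\label{thm:unbounded}Assume $(\dagger)$, and suppose that every real has a sharp
and $u_{2}=\omega_{2}$. Then no set of at most $\omega_{1}$ countable mice is
cofinal.
\end{thm}

\begin{proof}
Let $\F$ be a set of at most $\omega_{1}$ countable mice, and for $P\in\F$ let
$x_{P}$ be a real coding $P$. Since $x_{P}^{\#}$ exists,
$\omega_{1}^{+L[x_{P}]}<\omega_{2}$. As $u_{2}=\omega_{2}$, there is a real $y$
with $\omega_{1}^{+L[y]}>\omega_{1}^{+L[x_{P}]}$ for all $P\in\F$. By Lemma
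\ref{lem:bounding} it suffices to find a countable mouse $M$ and a stack of length
$\omega_{1}$ on $M$ whose direct limit has height at least $\omega_{1}^{+L[y]}$.

By Theorem \ref{thm:SW}, $y$ belongs to an inner model with three measurable
cardinals. Take a countable hull of a large rank initial segment of that model and
iterate its third measure out of the universe. This gives an inner model $N\ni y$
with measurable cardinals $\kappa<\Omega$ such that $V_{\Omega+1}^{N}$ is
countable. As $N$ is a class of $L[w]$ for a real $w$, it has no inner model with
a Woodin cardinal.

Let $\theta\in(\kappa,\Omega)$ be inaccessible in $N$, let $K=K^{N}$, and set
$M=K|\theta^{+K}$. If $h\in V$ is $N$-generic for $\col(\omega,\theta^{+K})$, then
$M$ is a countable mouse of $N[h]$ by the generic absoluteness of $K$. So $M$ is a
mouse by Lemma \ref{lem:basic}(3). Let $\langle N_{\xi},j_{\xi\zeta}\rangle$ be
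the linear iteration of $N$ by a normal measure on $\kappa$, and write $j=j_{01}$.

\begin{claim*}
In $V_{\Omega}^{N}$ there is a normal tree on $M$ with last model $j(M)$ whose main
branch does not drop and has the embedding $j\restriction M$.
\end{claim*}
\begin{proof}
Let $\T$ be the tree on $K$ given by Theorem \ref{thm:Schindler}. Since
$j(\theta)=\theta$, all embeddings along its main branch fix $\theta$. Let $\xi$ be
least on the main branch such that $i_{\xi\infty}^{\T}$ is the identity on
$\theta$. Then $i_{\xi\infty}^{\T}$ is the identity up to and including
$\theta^{+\M_{\xi}^{\T}}$, so $i_{0\xi}^{\T}(M)=j(M)$ and
$i_{0\xi}^{\T}\restriction M=j\restriction M$. The extenders used along
$[0,\xi]_{T}$ have critical points below $\theta$ and their embeddings fix
$\theta$, so their lengths are below $\theta$. By normality the same is true of all
extenders of $\T\restriction\xi+1$. Hence this tree can be regarded as a tree on $M$.
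\end{proof}

Let $\T_{0}$ be such a tree. By elementarity,
$\langle j_{0\xi}(M),j_{0\xi}(\T_{0}):\xi<\omega_{1}\rangle$ is a stack on $M$ with
direct limit $j_{0\omega_{1}}(M)$. Its trees are countable because
$j_{0\xi}(V_{\Omega}^{N})$ is countable for $\xi<\omega_{1}$. Since
$j_{0\omega_{1}}(\kappa)=\omega_{1}$, the height of the direct limit is greater than
$\omega_{1}^{+N_{\omega_{1}}}\geq\omega_{1}^{+L[y]}$.
\end{proof}

\section{The Mouse Order on Countable Mice\label{sec:order}}

In this section we show that under $(\dagger)$ there is a cofinal set of size at
most $\omega_{1}$. The picture is as follows. If there is no such set, then every
mouse of size $\omega_{1}$ is iterated past by a countable mouse. In Subsection
\ref{subsec:past} we use one such countable mouse to see that for club many
$\alpha$ the embeddings of countable hulls induce a total extender $E_{\alpha}$ on
$K|\omega_{1}$, which depends only on $\alpha$. These extenders are too strong for
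$K$, so the associated phalanxes are not iterable. In Subsection \ref{subsec:K} we
collect the witnesses for this in a single mouse $Q$ of size $\omega_{1}$. But $Q$
is iterated past by a second countable mouse, and by the lemma of Subsection
\ref{subsec:amalgam} this makes one of the phalanxes iterable after all. The
pieces are put together in Subsection \ref{subsec:proof}.

\subsection{Mice below a Countable Mouse\label{subsec:past}}

The following lemma is an elaboration of the proof that coiterations terminate.

\begin{lem}
\label{lem:trace}Suppose that the countable mouse $M$ iterates past the mouse $Q$,
and that $\kappa<\OR^{Q}$ is regular and uncountable in $V$. Then
\begin{enumerate}
\item $\kappa$ is a limit cardinal of $Q$, and
\item there are a sequence $\langle A_{\xi}:\xi<\kappa\rangle$ of subsets of
$\kappa$ and a club $C\subset\kappa$ such that
$\Pow{\alpha}\cap Q\subset\{A_{\xi}\cap\alpha:\xi<\alpha\}$ for all $\alpha\in C$.
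\end{enumerate}
\end{lem}

\begin{proof}
Let $(\T,\U)$ be the padded coiteration of $(M,Q)$. For $\xi<\kappa$ the model
$\M_{\xi}^{\T}$ has size less than $\kappa$. So the coiteration reaches stage
$\kappa$, and the extenders used before that stage have lengths cofinal in
$\kappa$. Hence $\M_{\kappa}^{\T}|\kappa=\M_{\kappa}^{\U}|\kappa$, and this premouse
has no largest cardinal. Let $\langle B_{\xi}:\xi<\kappa\rangle$ enumerate
$\Pow{\kappa}\cap\M_{\kappa}^{\T}$.

Let $\chi$ be large and let $X\prec H_{\chi}$ contain these objects, with
$|X|<\kappa$ and $\alpha=X\cap\kappa\in\kappa$. Let $\pi$ be the inverse of the
transitive collapse of $X$. As in the proof of the Comparison Lemma, $\alpha$ lies
on $[0,\kappa]_{T}$ and on $[0,\kappa]_{U}$ beyond all drops, the maps
$i_{\alpha\kappa}^{\T}$ and $i_{\alpha\kappa}^{\U}$ are the identity on $\alpha$,
and the four models at the stages $\alpha$ and $\kappa$ have the same subsets of
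$\alpha$. Since the earlier models of $\T$ have size less than $\kappa$, we also
have $i_{\alpha\kappa}^{\T}=\pi\restriction\M_{\alpha}^{\T}$ and
$i_{\alpha\kappa}^{\T}(\alpha)=\kappa$.

\begin{claim*}
$i_{\alpha\kappa}^{\U}(\alpha)\neq\kappa$.
\end{claim*}
\begin{proof}
Suppose otherwise, and let $A\in\Pow{\alpha}\cap\M_{\alpha}^{\U}$. Pick
$\xi<_{U}\alpha$ and $(\bar{A},\gamma)$ with
$i_{\xi\alpha}^{\U}((\bar{A},\gamma))=(A,\alpha)$. Then $\gamma\in X$, as it is the
preimage of $\kappa$ under $i_{\xi\kappa}^{\U}$. The set
$\Pow{\gamma}\cap\M_{\xi}^{\U}$ injects into $\Pow{\alpha}\cap\M_{\alpha}^{\T}$, so
it has size less than $\kappa$ and is contained in $X$. Thus
$i_{\alpha\kappa}^{\U}(A)=i_{\xi\kappa}^{\U}(\bar{A})\in X$, which gives
$i_{\alpha\kappa}^{\U}(A)=\pi(A)=i_{\alpha\kappa}^{\T}(A)$. So the first extenders
used along $[\alpha,\kappa]_{T}$ and $[\alpha,\kappa]_{U}$ are compatible. This is
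impossible in a coiteration.
\end{proof}

If $[0,\kappa]_{U}$ dropped, then its later models before $\kappa$ would have size
less than $\kappa$, and we would get $i_{\alpha\kappa}^{\U}(\alpha)=\kappa$ just as
for $\T$. So $i=i_{0\kappa}^{\U}$ exists.

Let $\tau<\kappa$ be a successor cardinal of $Q$. By induction on
$\xi<_{U}\kappa$ we have $i_{0\xi}^{\U}(\tau)<\kappa$. At successor steps this uses
that, by $GCH$ in the model, there are only $\tau'$ functions from a smaller
cardinal into a successor cardinal $\tau'$. It follows that $i_{\alpha\kappa}^{\U}$
and $\pi$ agree on $i_{0\alpha}^{\U}(\tau)+1$. By the Claim, $i(\tau)<\kappa$.

Suppose that $\kappa=\gamma^{+Q}$. By the last paragraph
$\gamma'=\sup i[\gamma]<\kappa$. The map $A\mapsto i(A)\cap\gamma'$ is an injection
of $\Pow{\gamma}\cap Q$, which has size $\kappa$, into
$\Pow{\gamma'}\cap\M_{\kappa}^{\U}$. But the latter set has size less than
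$\kappa$, since $\kappa$ is a limit cardinal of $\M_{\kappa}^{\U}$. This proves (1),
and it follows that $i[\kappa]\subset\kappa$ and hence $i[\alpha]\subset\alpha$.

For (2), set $A_{\xi}=i^{-1}[B_{\xi}]$. If $A\in\Pow{\alpha}\cap Q$, then
$i(A)\cap\alpha\in\M_{\alpha}^{\T}$, so $\pi(i(A)\cap\alpha)=B_{\xi}$ for some
$\xi<\alpha$. Then $B_{\xi}\cap\alpha=i(A)\cap\alpha$, and therefore
$A_{\xi}\cap\alpha=A$. Club many $\alpha$ arise from some $X$ as above.
\end{proof}

\subsection{The Amalgamation of Iteration Trees\label{subsec:amalgam}}

\begin{defn}
Let $X\prec H_{\omega_{2}}$ be countable. For a limit ordinal $\gamma\in X$ set
$\gamma^{-}=\sup(X\cap\gamma)$. If $\gamma^{-}<\gamma$, we call
$[\gamma^{-},\gamma)$ a \emph{gap} of $X$. An \emph{amalgam over $X$} is a pair of
elementary embeddings $e_{0},e_{1}:H_{\omega_{2}}\rightarrow H'$ into a possibly
ill-founded structure $H'$ such that
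\begin{itemize}
\item $e_{0}\restriction X=e_{1}\restriction X$, and
\item $e_{0}(\beta)<e_{1}(\beta')$ whenever $\beta$ and $\beta'$ lie in the same gap
of $X$.
\end{itemize}
We write $e$ for the common restriction of $e_{0}$ and $e_{1}$ to $X$.
\end{defn}

Every ordinal below $\sup(X\cap\omega_{2})$ lies either in $X$ or in exactly one
gap. The first gap is $[X\cap\omega_{1},\omega_{1})$.

\begin{lem}
\label{lem:exists}There is an amalgam over every countable $X\prec H_{\omega_{2}}$.
\end{lem}

\begin{proof}
We use compactness. Take two copies of the elementary diagram of $H_{\omega_{2}}$,
with constants $c_{a}^{0}$ and $c_{a}^{1}$. Add $c_{p}^{0}=c_{p}^{1}$ for $p\in X$,
and $c_{\beta}^{0}<c_{\beta'}^{1}$ for $\beta,\beta'$ in the same gap.

Given a finite part of this theory, interpret each $c_{a}^{1}$ by $a$, and
$c_{p}^{0}$ by $p$ for $p\in X$. Let $a_{1},\dots,a_{n}$ be the $a\notin X$ for
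which $c_{a}^{0}$ occurs. The relevant part of the first diagram is a true
statement about $a_{1},\dots,a_{n}$ with parameters in $X$. Add to it that
$a_{l}<\gamma$ whenever $a_{l}$ lies in the gap $[\gamma^{-},\gamma)$. By
elementarity some $\bar{a}_{1},\dots,\bar{a}_{n}\in X$ satisfy this statement, and
we interpret $c_{a_{l}}^{0}$ by $\bar{a}_{l}$. If $a_{l}\in[\gamma^{-},\gamma)$, then
$\bar{a}_{l}<\gamma^{-}$, so the required inequalities hold.
\end{proof}

We regard a premouse of $H'$ as a structure in $V$ in the obvious way. The
following is the key lemma of this section.

\begin{lem}
\label{lem:key}Assume $(\dagger)$. Let $M$ be a countable mouse and let $\T$ be a
normal tree on $M$ of length $\theta+1<\omega_{2}$. Let $Q$ be tidy and let
$k:Q\rightarrow R$ be elementary, where $R$ is a proper initial segment of
$\M_{\theta}^{\T}$. Suppose that $X\prec H_{\omega_{2}}$ is countable and contains
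these objects, and that $(e_{0},e_{1})$ is an amalgam over $X$.

Then there are a mouse $Q^{*}$ and an elementary embedding
$\sigma:Q^{*}\rightarrow e(Q)$ such that $e_{0}[Q]\cup e_{1}[Q]\subset\ran(\sigma)$.
\end{lem}

\begin{proof}
Let $\T'=e(\T)$, with models $M'_{\xi}$ and extenders $E'_{\xi}$, and set
\[
I=e_{0}[\theta+1]\cup e_{1}[\theta+1].
\]
This is a set of nodes of $\T'$. As an ordered set it arises from $\theta+1$ by
replacing every gap with its $e_{0}$-image followed by its $e_{1}$-image. So $I$ is
well-ordered in a type less than $\omega_{2}$. By elementarity, if $\xi\in I$ and
$\xi<e(\theta)$, then $\xi+1\in I$, and if $\xi+1\in I$, then $\xi$ and
$\pred_{T'}(\xi+1)$ are in $I$. For $\xi\in I$ all drops along $[0,\xi]_{T'}$ occur
at nodes in $I$, because a branch of $\T$ has only finitely many drops.

We will construct a normal tree $\St$ on $M$, indexed by $I$, with models $N_{\xi}$
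and extenders $F_{\xi}$, together with maps $\varphi_{\xi}:N_{\xi}\rightarrow M'_{\xi}$.
We write $N_{\xi+1}^{*}$ for the model to which $F_{\xi}$ is applied. Say that a
pair $(A,A')$ is \emph{matched over} $P\unlhd N_{\eta}$ if some $r\Sigma_{1}$-formula
defines $A$ over $P$ from a parameter $q$, and defines $A'$ over the corresponding
initial segment of $M'_{\eta}$ from $\varphi_{\eta}(q)$. We maintain the following.
\begin{itemize}
\item[(a)] The tree order, drops and degrees of $\St$ are those of $\T'$,
restricted to $I$.
\item[(b)] $\varphi_{\xi}$ is a near $\deg(\xi)$-embedding, and these maps commute
with the iteration maps of $\St$ and $\T'$.
\item[(c)] If $\zeta<\xi$, then $\varphi_{\zeta}$ sends $F_{\zeta}$ to $E'_{\zeta}$,
and $\varphi_{\xi}$ agrees with $\varphi_{\zeta}$ on $N_{\zeta}|\lh(F_{\zeta})$.
\item[(d)] If $\xi=e_{i}(\beta)$, then $e_{i}[\M_{\beta}^{\T}]\subset\ran(\varphi_{\xi})$.
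\item[(e)] For $a\in[\nu(F_{\xi})]^{<\omega}$, the pair
$((F_{\xi})_{a},(E'_{\xi})_{\varphi_{\xi}(a)})$ is matched over $N_{\xi+1}^{*}$.
\end{itemize}
Condition (e) is the device from \cite[Lemma 1.3]{Tame} for propagating near
embeddings. All fine structure of the $M'_{\xi}$ is computed in $H'$, and we never
use that these models are well-founded. The $N_{\xi}$ will be well-founded since
$M$ is $\omega_{2}$-iterable.

If $N_{\xi}$ is of type 3, then as usual $\varphi_{\xi}$ is a map between the
squashed structures, which we extend canonically to the ultrapowers by the top
extenders. Condition (d) passes to the extension. Let $\nu$ and $\nu'$ be the
natural lengths of the two top extenders. Then $\varphi_{\xi}[\nu]\subset\nu'$,
$\varphi_{\xi}(\nu)\geq\nu'$ by $r\Sigma_{1}$-elementarity, and
$\nu'\in\ran(\varphi_{\xi})$ by (d). So $\varphi_{\xi}(\nu)=\nu'$. Thus in all cases
our maps preserve the natural lengths of extenders.

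We start with $N_{0}=M$ and $\varphi_{0}=e\restriction M$. Here (d) holds because
$M\subset X$.

\medskip
\emph{The successor step.} Suppose that $\varphi_{\xi}$ is defined, where
$\xi=e_{i}(\beta)$ and $\beta<\theta$. By (d), $E'_{\xi}=e_{i}(E_{\beta}^{\T})$ is
either the top extender of $M'_{\xi}$ or in the range of $\varphi_{\xi}$. Let
$F_{\xi}$ be the corresponding extender of $N_{\xi}$ and let
$\kappa=\crt(F_{\xi})$. By (c), for all $\eta\in I$ below $\xi$ we have
$\lh(F_{\eta})<\lh(F_{\xi})$ and
\[
\kappa<\nu(F_{\eta})\iff\crt(E'_{\xi})<\nu(E'_{\eta}).
\]
As $\zeta=\pred_{T'}(\xi+1)$ is in $I$, the rules for normal trees make $\zeta$ the
predecessor of $\xi+1$ in $\St$ as well. By (b) and (d) for $\varphi_{\zeta}$, the
two trees drop to corresponding models and have the same degree $n$ at $\xi+1$.

Let $N_{\xi+1}=\Ult_{n}(N_{\xi+1}^{*},F_{\xi})$ and define $\varphi_{\xi+1}$ by the
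Shift Lemma, that is,
\[
\varphi_{\xi+1}([a,f])=[\varphi_{\xi}(a),\varphi_{\zeta}(f)].
\]
This gives (a), (c) and the commutativity in (b). Every element of
$\M_{\beta+1}^{\T}$ has the form $[a,f]$, where $a\in\M_{\beta}^{\T}$ and $f$ is given
by a parameter from $\M_{\pred_{T}(\beta+1)}^{\T}$. So (d) at $\xi+1$ follows from
(d) at $\xi$ and $\zeta$.

An $r\Sigma_{n+1}$ statement about $[a,f]$ in the ultrapower translates into an
$r\Sigma_{n+1}$ statement in $N_{\xi+1}^{*}$ about the parameters defining $f$ and
$(F_{\xi})_{a}$. The translation depends only on the formulas involved, see
\cite[\S4]{FSIT} and \cite[Lemma 1.3]{Tame}. Hence $\varphi_{\xi+1}$ is a near
$n$-embedding once we have the following Claim. Its proof follows that of the
Closeness Lemma \cite[6.1.5]{FSIT}.

\begin{claim*}
Condition (e) holds at $\xi$.
\end{claim*}
\begin{proof}
Let $A=(F_{\xi})_{a}$ and $A'=(E'_{\xi})_{\varphi_{\xi}(a)}$. The pair $(A,A')$ is
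matched over $N_{\xi}|\lh(F_{\xi})$, and a pair which is matched over an initial
segment of a model is matched over all longer ones. So we may assume
$\zeta<\xi$. Then $A\subset N_{\xi}|\tau$, where
$\tau=\kappa^{+N_{\xi}}\leq\lh(F_{\zeta})$.

Case 1: There is $\eta\in I$ with $\zeta<\eta\leq\xi$, $A\in N_{\eta}$, and
$\varphi_{\eta}(A)=A'$. By acceptability and (c) we may take $\eta=\zeta+1$. Then
$A=[b,f]_{F_{\zeta}}$ for some $b,f\in N_{\zeta}|\lh(F_{\zeta})$, and
$A'=[\varphi_{\zeta}(b),\varphi_{\zeta}(f)]_{E'_{\zeta}}$. So the pair is matched
over $N_{\zeta}|\lh(F_{\zeta})\unlhd N_{\xi+1}^{*}$.

Case 2: Otherwise. Let $\eta\in I$ with $\zeta<\eta\leq\xi$. By the case hypothesis
the pair is not matched over a proper initial segment of $N_{\eta}$. Nor is it
matched over $N_{\eta}$ if $\deg(\eta)>0$, since then $\tau<\rho_{1}^{N_{\eta}}$ and
$\varphi_{\eta}$ is $r\Sigma_{2}$-elementary. In particular, $F_{\xi}$ is the top
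extender of $N_{\xi}$.

Now let $\eta$ be least such that $\zeta<\eta\leq_{S}\xi$, $(\eta,\xi]_{S}$ does not
drop in model, and the pair is matched over $N_{\eta}$. If $\eta$ were a limit, we
could pull the parameter back to an earlier node from which on the critical points
are above $\tau$ in $\St$ and above $\varphi_{\xi}(\tau)$ in $\T'$. So
$\eta=\gamma+1$ for some $\gamma\geq\zeta$, and $\deg(\eta)=0$.

The top extender of $N_{\eta}$ has critical point $\kappa$. Hence $\kappa$ is in the
range of the ultrapower map by $F_{\gamma}$, and as $\kappa<\nu(F_{\gamma})$, we get
$\kappa<\tau<\crt(F_{\gamma})$. By (e) at $\gamma$ and the translation mentioned
above, the pair is matched over $N_{\eta}^{*}$. Since $\kappa<\crt(F_{\gamma})$, we
have $\pred_{S}(\eta)\geq\zeta$. The case hypothesis and the minimality of $\eta$
exclude $\pred_{S}(\eta)>\zeta$. So $\pred_{S}(\eta)=\zeta$, and
$N_{\eta}^{*}\unlhd N_{\xi+1}^{*}$, again because $\kappa<\crt(F_{\gamma})$.
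\end{proof}

\emph{The limit step.} Let $\xi$ be a limit point of $I$, and let $c$ be the cofinal
well-founded branch of $\St\restriction\xi$ given by the iterability of $M$. The
next Claim is where we use that there are only finitely many copies of $\T$.

\begin{claim*}
$c=I\cap[0,\xi)_{T'}$.
\end{claim*}
\begin{proof}
Pick $i\in\{0,1\}$ such that $c\cap\ran(e_{i})$ is cofinal in $c$. Set
\[
b=\{\beta\leq\theta:e_{i}(\beta)\in c\}\quad\text{and}\quad\eta=\sup b.
\]
By (a), $b$ is a cofinal branch of $\T\restriction\eta$ with only finitely many
drops. For $\beta\in b$, condition (d) gives an embedding
\[
\varphi_{e_{i}(\beta)}^{-1}\circ e_{i}:\M_{\beta}^{\T}\rightarrow N_{e_{i}(\beta)}.
\]
By (b) these embeddings commute with the iteration maps on a tail of $b$. So
$\M_{b}^{\T}$ embeds into the direct limit along $c$ and is well-founded. By Lemma
\ref{lem:basic}(1), $b=[0,\eta)_{T}$.

Since $e_{i}[b]\subset c$ is cofinal in $I\cap\xi$, it remains to see that
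$e_{i}[b]\subset[0,\xi)_{T'}$. This is clear if $\xi=e_{i}(\eta)$. Otherwise
$\xi=e_{1-i}(\eta')$ for some $\eta'$ in a gap $[\gamma^{-},\gamma)$ with
$\gamma\leq\theta$. As $e_{i}[\eta]$ is cofinal in $I\cap\xi$, our description of
the order of $I$ shows that $\eta'=\gamma^{-}$. It also shows that $\eta=\gamma$ if
$i=0$, and $\eta=\gamma^{-}$ if $i=1$. The branch $[0,\gamma)_{T}$ is club in
$\gamma$ and belongs to $X$, so $\gamma^{-}<_{T}\gamma$. Therefore $\xi$ and all
elements of $e_{i}[b]$ lie on $[0,e(\gamma)]_{T'}$, which suffices.
\end{proof}

So we let $N_{\xi}$ be the direct limit along $c$ and define $\varphi_{\xi}$ by
commutativity. Conditions (a)--(c) follow as in the usual copying construction.
For (d), let $\xi=e_{j}(\gamma)$, where $j\in\{0,1\}$, and let
$u\in\M_{\gamma}^{\T}$. Then $u=i_{\beta\gamma}^{\T}(\bar{u})$ for some
$\beta<_{T}\gamma$. By the Claim $e_{j}(\beta)\in c$, and
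$e_{j}(\bar{u})\in\ran(\varphi_{e_{j}(\beta)})$ by induction. Hence
$e_{j}(u)\in\ran(\varphi_{\xi})$. This completes the construction of $\St$.

\medskip
Let $\varphi=\varphi_{e(\theta)}$. By (d) there is $R^{*}\lhd N_{e(\theta)}$ with
$\varphi(R^{*})=e(R)$, and $\varphi[R^{*}]$ is an elementary substructure of $e(R)$
which contains $e_{0}[R]\cup e_{1}[R]$. Let $Z$ be the Skolem hull of
$e_{0}[Q]\cup e_{1}[Q]$ in $e(Q)$, formed in $V$. Since
$e(k)\circ e_{i}=e_{i}\circ k$ for both $i$, the map $e(k)$ sends $Z$ into
$\varphi[R^{*}]$. So $Z$ is well-founded and its transitive collapse $Q^{*}$ embeds
elementarily into $R^{*}$. Thus $Q^{*}\leq^{*}M$, and $Q^{*}$ is a mouse by Lemma
\ref{lem:basic}(2).
\end{proof}

\subsection{The Core Models of the $L[B]$\label{subsec:K}}

Hypothesis $(\dagger)$ only provides core models inside the models $L[B]$. We first
arrange that these agree below $\omega_{1}$.

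\begin{defn}
A set $B\subset\omega_{1}$ is \emph{correct} if $\omega_{1}^{L[B]}=\omega_{1}$, and
$J_{\omega_{1}}(\RR\cap L[B])$ and $J_{\omega_{1}}(\RR)$ satisfy the same formulas
with parameters from $\RR\cap L[B]$.
\end{defn}

\begin{lem}
\label{lem:correct}Every $A\subset\omega_{1}$ belongs to $L[B]$ for some correct $B$.
If $(\dagger)$ holds and $B_{0}\in L[B]$ are both correct, then
$K^{L[B_{0}]}|\omega_{1}=K^{L[B]}|\omega_{1}$.
\end{lem}

\begin{proof}
We may assume $\omega_{1}^{L[A]}=\omega_{1}$. For a real $x$ let $G(x)\subset\omega$
code a witness for each statement $\exists y\in\RR\,\psi(x,y)$ which is true in
$J_{\omega_{1}}(\RR)$. Let $\dot{G}=\{(x,n):n\in G(x)\}$ and $N=L[A,\dot{G}]$. Then
$N$ is closed under $G$. Transitive collapses do not move reals, so by condensation
every real of $N$ belongs to some $L_{\gamma}[A\cap\alpha,\dot{G}]$ with
$\alpha,\gamma<\omega_{1}$. Hence $N\models CH$, and $N=L[B]$ for a set
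$B\subset\omega_{1}$ coding $A$ and $\dot{G}\cap N$.

Every element of $J_{\omega_{1}}(\RR)$ is definable there from a real. So the
elements which are definable from reals of $N$ form an elementary substructure. It
contains all countable ordinals and its reals are those of $N$, so it collapses to
$J_{\omega_{1}}(\RR\cap N)$. Thus $B$ is correct.

The second assertion follows from the last part of Theorem \ref{thm:JS}.
\end{proof}

If $(\dagger)$ holds and $B^{\#}$ exists, then the full theory of \cite{CMIP}
applies in $L[B]$, with a Silver indiscernible $\Omega$ in place of the measurable
cardinal, see \cite[Sections 3 and 5]{Max}. We use this in the next lemma. The
Claim in its proof is Steel's argument for \cite[8.6]{CMIP}, compare also
\cite[Lemma 15]{CZ}.

\begin{lem}
\label{lem:witness}Assume $(\dagger)$. Suppose that $B$ is correct and $B^{\#}$
exists, and let $K=K^{L[B]}$. Let $D\subset\omega_{1}$ and let
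$\langle E_{\alpha}:\alpha\in D\rangle\in L[B]$ be such that $E_{\alpha}$ is an
$(\alpha,\omega_{1})$-extender over $K$ with $i_{E_{\alpha}}(K|\alpha)=K|\omega_{1}$.

Then $L[B]$ has a mouse $Q\rhd K|\omega_{1}$ of size $\omega_{1}$ such that for no
$\alpha\in D$ the phalanx $(Q,\Ult(Q,E_{\alpha}),\omega_{1})$ is countably iterable
in $V$.
\end{lem}

\begin{proof}
Work in $L[B]$. Let $W$ be a soundness witness for $K|\omega_{2}$. So $W$ is an
$\Omega+1$-iterable weasel in which $\Omega$ is thick, $K|\omega_{2}\lhd W$, and
$K|\omega_{2}\subset\Hull^{W}(\Gamma)$ for every thick $\Gamma$.

\begin{claim*}
For $\alpha\in D$, the phalanx $(W,\Ult(W,E_{\alpha}),\omega_{1})$ is not
$\Omega+1$-iterable.
\end{claim*}
\begin{proof}
Suppose it is, write $E=E_{\alpha}$, and coiterate $W$ with the phalanx. As $\Omega$
is thick in $W$ and in $\Ult(W,E)$, the two sides reach the same last model $Z$
without drops on the main branches, and the embeddings have thick sets of fixed
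points. Let $i:W\rightarrow Z$ be the embedding on the side of $W$, and let $j$ be
the one on the side of the phalanx.

If the main branch of the phalanx side starts at $W$, then $\crt(j)<\omega_{1}$.
Since $i$ and $j$ agree on a thick set, they agree on $K|\omega_{2}$. So the first
extenders on the two main branches are compatible, which is impossible.

Hence $j:\Ult(W,E)\rightarrow Z$, and $j$ is the identity on $\omega_{1}$. Now $i$
and $j\circ i_{E}$ agree on $K|\omega_{2}$. Let $F$ be the first extender used in
$i$. Then $\crt(F)=\alpha$. All extenders in the coiteration have length greater
than $\omega_{1}$, so $\nu(F)\geq\omega_{1}$ and $F\restriction\omega_{1}=E$. By the
initial segment condition and acceptability, $E\restriction\beta\in K$ for all
$\beta<\omega_{1}$. Since $i_{E}(K|\alpha)=K|\omega_{1}$, these extenders witness that
$\alpha$ is a Shelah cardinal in $K$. Contradiction!
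\end{proof}

By the proof of \cite[6.14]{CMIP}, for every sufficiently large successor cardinal
$\theta<\Omega$ of $W$ the phalanx $(W|\theta,\Ult(W|\theta,E_{\alpha}),\omega_{1})$
is not countably iterable. Fix a $\theta$ which works for all $\alpha\in D$. Let $Y$
be an elementary substructure of a large $H_{\chi}$ which has size $\omega_{1}$ and
contains $W|\theta$, the sequence of the $E_{\alpha}$, and all countable ordinals.
Let $Q$ be the image of $W|\theta$ under the transitive collapse of $Y$. The collapse
fixes each $E_{\alpha}$, and $Y$ contains a countable witness for each of the failures
of iterability. So $Q$ is as desired in $L[B]$, and by Lemma \ref{lem:basic}(3) the
witnesses are not iterable in $V$ either.
\end{proof}

\subsection{The Cofinality of the Mouse Order\label{subsec:proof}}

We come to the main theorem of this section. It does not assume any sharps.

\begin{thm}
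\label{thm:cofinal}Assume $(\dagger)$. Then there is a cofinal set of at most
$\omega_{1}$ countable mice.
\end{thm}

\begin{proof}
Suppose that there is no such set.

\begin{claim*}
Let $B$ be correct and let $Q$ be a mouse in the sense of $L[B]$. Then $Q$ is a mouse,
and some countable mouse iterates past $Q$.
\end{claim*}
\begin{proof}
Let $\chi$ be large. For countable $X\prec H_{\chi}$ with $B,Q\in X$ let $Q_{X}$ be the
collapse of $X\cap Q$. By condensation, $Q_{X}\in L_{\gamma}[B\cap\alpha]$ for some
$\alpha,\gamma<\omega_{1}$. So there are at most $\omega_{1}$ different $Q_{X}$, and each
of them is countable in $L[B]$. By absoluteness $Q_{X}$ embeds elementarily into $Q$
in $L[B]$, so $Q_{X}$ is a mouse by Lemma \ref{lem:basic}(3). Hence $Q$ is a mouse.

By our assumption there is a countable mouse $M$ such that $M\not\leq^{*}Q_{X}$ for all
$X$. If $M\leq^{*}Q$, then $M\leq^{*}Q_{X}$ for any $X$ which contains $M$ and a witness
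for this. We may assume that $\chi$ was so large that $H_{\chi}$ has such a witness for
every countable $M\leq^{*}Q$. So $M\not\leq^{*}Q$, and $M$ iterates past $Q$ by Lemma
\ref{lem:basic}(4).
\end{proof}

\begin{claim*}
If $B$ is correct, then $B^{\#}$ exists.
\end{claim*}
\begin{proof}
Suppose not, and let $\lambda=\aleph_{\omega}$. By Jensen's Covering Lemma for $L[B]$,
$\lambda$ is singular in $L[B]$ and $\lambda^{+L[B]}=\lambda^{+}$. Let $K=K^{L[B]}$. By
Theorem \ref{thm:JS}, $\lambda^{+}$ is a successor cardinal of $Q=K|\lambda^{++K}$. This
contradicts the previous Claim and Lemma \ref{lem:trace}(1) for $\kappa=\lambda^{+}$.
\end{proof}

Fix a correct $B_{0}$ and set $W_{0}=K^{L[B_{0}]}|\omega_{1}$. Apply the first Claim and
Lemma \ref{lem:trace} with $\kappa=\omega_{1}$ to a longer tidy initial segment of
$K^{L[B_{0}]}$. We see that $W_{0}$ has no largest cardinal, and we get a sequence
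$\vec{A}=\langle A_{\xi}:\xi<\omega_{1}\rangle$ and a club $C$ such that
\[
\Pow{\alpha}\cap W_{0}\subset\{A_{\xi}\cap\alpha:\xi<\alpha\}\quad\text{for all }\alpha\in C.
\]

Let $X\prec H_{\omega_{2}}$ be countable with $W_{0},\vec{A},C\in X$. Let
$\alpha=X\cap\omega_{1}$ and let $\pi$ be the inverse of the collapse of $X$. Then
$\alpha\in C$, $\pi(W_{0}|\alpha)=W_{0}$, and $\pi(A_{\xi}\cap\alpha)=A_{\xi}$ for
$\xi<\alpha$. Using the canonical enumeration of $W_{0}|\alpha$, it follows that every
subset of $W_{0}|\alpha$ in $W_{0}$ is in the domain of $\pi$, and that its image
depends only on $\alpha$ and not on $X$. So we can define an
$(\alpha,\omega_{1})$-extender $E_{\alpha}$ over $W_{0}$ by
\[
A\in(E_{\alpha})_{a}\iff a\in\pi(A),
\]
where $a\in[\omega_{1}]^{<\omega}$ and $A\in\Pow{[\alpha]^{|a|}}\cap W_{0}$. The map
$[a,f]\mapsto\pi(f)(a)$ embeds $i_{E_{\alpha}}(W_{0}|\alpha)$ elementarily into $W_{0}$,
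and its range contains $\omega_{1}$. Hence $i_{E_{\alpha}}(W_{0}|\alpha)=W_{0}$. Let $D$
be the set of all $\alpha$ which arise in this way.

By Lemma \ref{lem:correct} there is a correct $B$ such that $B_{0}$ and
$\langle E_{\alpha}:\alpha\in D\rangle$ are in $L[B]$, and then
$K^{L[B]}|\omega_{1}=W_{0}$. By the second Claim, Lemma \ref{lem:witness} applies. Let
$Q$ be the mouse it provides. By the first Claim, some countable mouse $M$ iterates
past $Q$. As $Q$ has size $\omega_{1}$, this gives a normal tree $\T$ on $M$ of length
$\theta+1<\omega_{2}$, some $R\lhd\M_{\theta}^{\T}$, and an elementary
$k:Q\rightarrow R$.

Now take a countable $X\prec H_{\omega_{2}}$ which contains $W_{0}$, $\vec{A}$, $C$, $M$,
$\T$, $Q$, $R$ and $k$, with $\alpha$ and $\pi$ as before. Then $\alpha\in D$, and
$E_{\alpha}$ is derived from this $\pi$. Let $(e_{0},e_{1})$ be an amalgam over $X$, and
let $\sigma:Q^{*}\rightarrow e(Q)$ be given by Lemma \ref{lem:key}.

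\begin{claim*}
If $a\in[\omega_{1}]^{<\omega}$ and $A\in\Pow{[\alpha]^{|a|}}\cap Q$, then
$A\in(E_{\alpha})_{a}$ iff $e_{0}(a)\in e_{1}(A)$.
\end{claim*}
\begin{proof}
Since $[\alpha,\omega_{1})$ is a gap of $X$, we have $e_{0}(a)\subset e_{1}(\alpha)$.
Moreover, $\pi(A)\in X$ and $A=\pi(A)\cap[\alpha]^{|a|}$. Therefore
\[
a\in\pi(A)\iff e_{0}(a)\in e_{0}(\pi(A))=e_{1}(\pi(A))\iff e_{0}(a)\in e_{1}(A).\qedhere
\]
\end{proof}

By the Claim and \L o\'{s}'s Theorem, we obtain elementary embeddings
$\sigma_{0}:Q\rightarrow Q^{*}$ and $\sigma_{1}:\Ult(Q,E_{\alpha})\rightarrow Q^{*}$ by
setting
\[
\sigma_{0}(u)=\sigma^{-1}(e_{0}(u))\quad\text{and}\quad
\sigma_{1}([a,f])=\sigma^{-1}\bigl(e_{1}(f)(e_{0}(a))\bigr).
\]
For $\beta<\omega_{1}$ we have $\sigma_{1}(\beta)=\sigma^{-1}(e_{0}(\beta))=\sigma_{0}(\beta)$,
so the two maps agree on $Q|\omega_{1}$. Hence $(\sigma_{0},\sigma_{1})$ copies trees on
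countable elementary substructures of $(Q,\Ult(Q,E_{\alpha}),\omega_{1})$ to trees on
countable elementary substructures of the mouse $Q^{*}$. So this phalanx is countably
iterable, contrary to the choice of $Q$.
\end{proof}

\begin{rem*}
Suppose that there is a measurable cardinal and no inner model with a Woodin cardinal.
Schimmerling and Steel showed in \cite{Max} that $K|\omega_{2}$ is universal, so each
countable mouse is out-iterated by a proper initial segment of $K|\omega_{2}$. By Theorem
\ref{thm:cofinal}, a single $K|\gamma$ with $\gamma<\omega_{2}$ is then universal for all
countable mice. An example of Jensen, described in \cite[Section 1]{CZ}, shows that one
cannot always take $\gamma=\omega_{1}$.
\end{rem*}

\section{The Strength of $u_{2}=\omega_{2}$\label{sec:main}}

In this final section we return to the question from \cite{Max}.

\begin{thm}
\label{thm:main}Suppose that every real has a sharp and $u_{2}=\omega_{2}$. Then there is
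an inner model with a Woodin cardinal. In fact, for every real $x$ there is
$B\subset\omega_{1}$ such that $L[B]$ has an inner model which contains $x$ and has a
Woodin cardinal.
\end{thm}

\begin{proof}
Theorems \ref{thm:unbounded} and \ref{thm:cofinal} together show that $(\dagger)$ fails.
This is the assertion for $x=\emptyset$. For arbitrary $x$ the same proof applies with
premice and core models built over $x$, and with $(\dagger)$ restricted to inner models
containing $x$. One only has to choose the real $y$ and the sets $B$ so that they code $x$.
\end{proof}

\begin{cor}
\label{cor:det}Suppose that every subset of $\omega_{1}$ has a sharp and
$u_{2}=\omega_{2}$. Then $\boldsymbol{\Delta}_{2}^{1}$-determinacy holds.
\end{cor}

\begin{proof}
Let $x$ be a real and let $B$ be as in Theorem \ref{thm:main}. A countable hull of
$B^{\#}$ gives an $\alpha<\omega_{1}$ such that $L[B\cap\alpha]$ also has an inner model
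$N\ni x$ with a Woodin cardinal $\delta$. If we choose $\delta$ minimal, then it is below
the first Silver indiscernible of $L[B\cap\alpha]$ above $\alpha$, so
$\Pow{\delta}\cap N$ is countable. Let $g\in V$ be $N$-generic for $\col(\omega,\delta)$.
By a theorem of Woodin, see \cite[Section 6]{Neeman}, $N[g]$ satisfies
$\Delta_{2}^{1}(x)$-determinacy.

By Shoenfield absoluteness, two $\Sigma_{2}^{1}(x)$ formulas which define complementary sets
in $V$ do so in $N[g]$, and a winning strategy of $N[g]$ for the corresponding game is
winning in $V$.
\end{proof}

\begin{rem*}
The consistency strength of $ZFC$ + ``every real has a sharp'' + $u_{2}=\omega_{2}$ is
thus at least that of a Woodin cardinal, and at most that of a Woodin cardinal with a
measurable cardinal above. We do not determine its exact position in this interval. We
also do not know whether sharps for reals suffice in Corollary \ref{cor:det}.
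\end{rem*}

\begin{thebibliography}{99}
\bibitem{CZ} A.~E. Caicedo and M.~Zeman. Downward transference of mice and universality of local core models. \emph{J. Symb. Log.} 82, 2017.
\bibitem{FW} S.~D. Friedman and W.~H. Woodin. $\boldsymbol{\delta}_{2}^{1}$ without sharps. \emph{Proc. Amer. Math. Soc.} 124, 1996.
\bibitem{FS} G.~Fuchs and R.~Schindler. The solidity and nonsolidity of initial segments of the core model. \emph{J. Symb. Log.} 83, 2018.
\bibitem{Hjorth} G.~Hjorth. A boundedness lemma for iterations. \emph{J. Symb. Log.} 66, 2001.
\bibitem{JS} R.~Jensen and J.~R. Steel. $K$ without the measurable. \emph{J. Symb. Log.} 78, 2013.
\bibitem{KS} J.~Kruschewski and F.~Schlutzenberg. On a conjecture regarding the mouse order for weasels. arXiv preprint, July 2022.
\bibitem{FSIT} W.~J. Mitchell and J.~R. Steel. \emph{Fine Structure and Iteration Trees}. Lecture Notes in Logic 3, Springer, 1994.
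\bibitem{Neeman} I.~Neeman. Determinacy in $L(\RR)$. In \emph{Handbook of Set Theory}, Springer, 2010.
\bibitem{Tame} E.~Schimmerling and J.~R. Steel. Fine structure for tame inner models. \emph{J. Symb. Log.} 61, 1996.
\bibitem{Max} E.~Schimmerling and J.~R. Steel. The maximality of the core model. \emph{Trans. Amer. Math. Soc.} 351, 1999.
\bibitem{Iterates} R.~Schindler. Iterates of the core model. \emph{J. Symb. Log.} 71, 2006.
\bibitem{Simple} R.~Schindler. A simple proof of $\Sigma_{3}^{1}$ correctness of $K$. Preprint.
\bibitem{Stacks} F.~Schlutzenberg. Iterability for (transfinite) stacks. \emph{J. Math. Log.} 21, 2021.
\bibitem{CMIP} J.~R. Steel. \emph{The Core Model Iterability Problem}. Lecture Notes in Logic 8, Springer, 1996.
\bibitem{Outline} J.~R. Steel. An outline of inner model theory. In \emph{Handbook of Set Theory}, Springer, 2010.
\bibitem{Pairs} J.~R. Steel. \emph{A Comparison Process for Mouse Pairs}. Lecture Notes in Logic 51, Cambridge University Press, 2022.
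\bibitem{SW} J.~R. Steel and P.~D. Welch. $\Sigma_{3}^{1}$ absoluteness and the second uniform indiscernible. \emph{Israel J. Math.} 104, 1998.
\bibitem{Woodin} W.~H. Woodin. \emph{The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}. De Gruyter, 1999.
\end{thebibliography}

\end{document}
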